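\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{clai}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{que}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exes}[thm]{Examples}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sm}{\smallsetminus}

\title{The sharp exponent for the volume of spheres\\
in groups of polynomial growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a non-compact locally compact group of polynomial growth,
generated by a compact symmetric set $U$ containing $1$. We show that
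$$\frac{\mu(U^{n+1}\sm U^n)}{\mu(U^n)}=n^{-1+o(1)}.$$
Thus Tessera's bound $O(n^{-\delta})$ for this ratio holds for every
$\delta<1$. For finitely generated nilpotent groups of step $s\geq 3$,
the best exponent known before was $\delta=1/s$. When $G$ is finitely
generated, we bound the factor $n^{o(1)}$ by $\exp(C(\log\log n)^C)$.
The upper bounds hold for neighborhoods of arbitrary bounded sets, in a
class of metric measured spaces which resemble a Carnot group at large
scale. They yield rates of convergence for ergodic averages over balls.
\end{abstract}

\section{Introduction}

Throughout, $G$ is a non-compact locally compact group, generated by a
compact symmetric set $U$ containing $1$, and $\mu$ is a Haar measure on
$G$. We assume that $G$ has polynomial growth, so that $\mu(U^n)$ is
comparable to $n^Q$ for large $n$, for some integer $Q\geq1$. Greenleaf
\cite{Green} raised the problem of whether the balls $U^n$ form a
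F\o lner sequence. They do, by the volume asymptotics of Pansu \cite{Pan}
and Breuillard \cite{Br}. Tessera \cite{Te} proved the quantitative
statement
\begin{equation}\label{tes}
\mu(U^{n+1}\sm U^n)\leq Cn^{-\delta}\mu(U^n)
\end{equation}
for some $\delta>0$ coming from the doubling constant. His argument,
found earlier by Colding and Minicozzi \cite[Lemma 3.3]{CM}, applies to
all doubling spaces with a weak geodesic property, called (M). He
observed that one can take $\delta=1$ in abelian groups, and asked
whether this is true in every group of polynomial growth.

Better exponents have since been obtained for finitely generated groups,
as consequences of estimates $|U^n|=cn^Q+O(n^{Q-\delta})$. For nilpotent
groups of step $s\leq2$, an earlier theorem of Stoll \cite{St} gives
$\delta=1$. For $s\geq3$, Breuillard and Le Donne \cite{BL} obtained
$\delta=2/(3s)$, and Gianella \cite{Gi} obtained $\delta=1/s$. Bodart
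\cite[\S2.3]{Bo} extended these results to virtually nilpotent groups,
with $\delta=1$ for $s\leq2$ and an exponent at most $1/s$ for $s\geq3$.
To our knowledge these are the best bounds available. For general
locally compact groups this route is closed, because the asymptotics of
$\mu(U^n)$ can converge arbitrarily slowly \cite{Br}.

In this article we prove that \emph{(\ref{tes}) holds for every
$\delta<1$, in every group of polynomial growth}. No $\delta>1$ is
possible, and in fact
$$\lim_{n\to\infty}\frac{\log\mu(U^{n+1}\sm U^n)}{\log n}=Q-1.$$
For finitely generated groups we prove, more precisely, that for large $n$
$$cn^{Q-1}\leq|U^{n+1}\sm U^n|\leq n^{Q-1}\exp\big(C(\log\log n)^C\big).$$
So Tessera's question has a positive answer up to a subpolynomial factor.
We do not settle the endpoint $\delta=1$.

As in \cite{Te}, the result for groups follows from a theorem on metric
measured spaces. Doubling and Property (M) do not suffice for exponents
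close to $1$, and we assume instead that large balls embed in a Carnot
group with sublinear error. The heart of the matter is then the case of a
Carnot group. Consider a geodesic from a point of a sphere of radius $n$
to its center. We divide the range of scales $[1,n]$ into only
$(\log\log n)^{O(1)}$ intervals $[a,b]$ with the following property: the
first $b$ units of the geodesic can be replaced by a segment of a
one-parameter subgroup, at an extra cost $O(a)$. Right translations along
this subgroup preserve the measure and push the sphere off itself. On
each interval this gains the full factor $a/b$, up to a constant.

To modify geodesics we use the error correction method of Leonardi and
Monti \cite{LM}, developed further in \cite{MPV,HL}. We owe most to
Hakavuori and Le Donne \cite{HL}. Lemma~\ref{correct} below is a form of
their perturbation lemma. The alternative between lowering the step and
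lying near a hyperplane also comes from their study of blowups and
blowdowns of geodesics. What we add is a division of the scales which
makes this alternative usable at all scales at once, and the passage from
there to volume estimates.

An application to ergodic averages is given in Section~\ref{ergo}. The
proofs of the main results are in Section~\ref{proofs}.

\section{Main results}

\subsection{Property (C)}

A Carnot group $\G$ is a simply connected Lie group whose Lie algebra is
a sum $V_1\oplus\dots\oplus V_s$, with $[V_1,V_j]=V_{j+1}$ and
$V_{s+1}=0$. We call $m=\dim V_1\geq1$ its rank, $s$ its step and
$Q=\sum_j j\dim V_j$ its homogeneous dimension. We always equip $\G$ with
the left invariant sub-Finsler distance $d$ given by some norm
$\|\cdot\|$ on $V_1$, and we write $|g|=d(1,g)$. This distance is proper
and geodesic, and the dilation by $t$ multiplies it by $t$. The Haar
measure is bi-invariant, and balls of radius $r$ have measure $cr^Q$. See
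\cite{LD} for these facts.

\begin{defn}\label{C}
A metric space $(X,d)$ has Property (C), with model $\G$, if the
following two conditions hold.
\begin{enumerate}
\item There is $c_0\geq0$ such that, for all $x,y\in X$ and
$0\leq t\leq d(x,y)$, some $z\in X$ satisfies $d(x,z)\leq t+c_0$ and
$d(z,y)\leq d(x,y)-t+c_0$.
\item There is a function $\omega(R)=o(R)$ such that, for all $x\in X$
and $R\geq1$, some map $f:B(x,R)\to\G$ satisfies
$$|d(f(y),f(z))-d(y,z)|\leq\omega(R)\quad\forall y,z\in B(x,R).$$
\end{enumerate}
We say that the rate is polynomial if $\omega(R)=O(R^{1-\alpha})$ for
some $0<\alpha<1$.
\end{defn}

\begin{exes}
The first condition implies Property (M). It holds in geodesic spaces,
in connected graphs and for word metrics. A simply connected nilpotent
Lie group with a left invariant Riemannian or sub-Finsler metric has
Property (C) with polynomial rate, by \cite[Theorem 1.1]{LNT}. Word
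metrics are treated in \S\ref{groupproof}.
\end{exes}

\subsection{The main theorem}

For $A\subset X$, put $B(A,n)=\{y\in X:\ d(y,A)\leq n\}$ and
$S(A,n)=B(A,n+1)\sm B(A,n)$. We require balls to be measurable, and use
outer measure for other sets. We also put
$$\lambda(t)=\log\log(t+e^e),$$
which is increasing and at least $1$ for $t\geq 0$.

\begin{thm}\label{main}
Let $(X,d,\mu)$ be a metric measured space with Property (C), whose model
has rank $m$, step $s$ and homogeneous dimension $Q$. Assume that, for
some $C_0,R_0\geq1$,
\begin{equation}\label{vol}
C_0^{-1}R^Q\leq\mu(B(x,R))\leq C_0R^Q\quad\forall x\in X,\ \forall R\geq R_0.
\end{equation}
Then for every $\eps>0$ there is $C<\infty$ such that, for every nonempty
bounded set $A\subset X$ and every $n\geq2R_0$,
\begin{equation}\label{global}
\mu(S(A,n))\leq Cn^{\eps}\,\frac{\mu(B(A,n))}{n},
\end{equation}
and, for all $x\in S(A,n)$ and $1\leq R\leq n$,
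\begin{equation}\label{local}
\mu\big(S(A,n)\cap B(x,R)\big)\leq CR^{\eps}\,R^{Q-1}.
\end{equation}
If the rate is polynomial, the factors $Cn^\eps$ and $CR^\eps$ can be
replaced by $\exp(C\lambda(n)^{m+s})$ and $\exp(C\lambda(R)^{m+s})$.
\end{thm}

We deduce this from an estimate in the model. Denote by $Y_t$ the open
$t$-neighborhood of a set $Y$.

\begin{thm}\label{carnot}
Let $\G$ be a Carnot group of rank $m$ and step $s$, with Haar measure
$\mu$. There is $C<\infty$ with the following property. Let
$E\subset\G$ be nonempty, let $0<r\leq T$, and let $Y$ be a bounded set
such that $|d(y,E)-T|\leq r$ for all $y\in Y$. Then
$$\mu(Y_r)\leq\frac rT\,\exp\big(C\lambda(T/r)^{m+s-1}\big)\,\mu(Y_T).$$
\end{thm}

\subsection{Optimality}

\noindent{\bf The exponent.} In groups, the following classical
isoperimetric argument rules out $\delta>1$, even along a subsequence.

\begin{prop}\label{lower}
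For all $n\geq1$, $k\geq1$ and $g\in U^k$,
\begin{equation}\label{telescope}
\mu(U^ng\sm U^n)\leq k\,\mu(U^{n+1}\sm U^n).
\end{equation}
Consequently $\mu(U^{n+1}\sm U^n)\geq\mu(U^n)/(2n+1)$.
\end{prop}

\begin{proof}
Write $g=u_1\cdots u_k$ with $u_i\in U$. The set $U^ng\sm U^n$ is covered
by the $k$ sets $(U^nu_i\sm U^n)u_{i+1}\cdots u_k$. Groups of polynomial
growth are unimodular, so (\ref{telescope}) follows. As $G$ is not
compact, we can pick $g\in U^{2n+1}\sm U^{2n}$. Then $U^ng$ is disjoint
from $U^n$, which gives the second assertion.
\end{proof}

\noindent{\bf Property (C).} It is not enough to assume that $X$ is
quasi-isometric to a Carnot group. Indeed, Tessera
\cite[Theorem 4.9]{Te2} has constructed a doubling graph, quasi-isometric
to $\Z^2$, in which $|S(x,n)|\geq cn^{-a}|B(x,n)|$ for some $a<1$ and
infinitely many $n$.

\subsection{The case of groups with polynomial growth}

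\begin{thm}\label{group}
Let $G$ and $U$ be as in the introduction. There is $n_0$ such that, for
every $\eps>0$, some $C<\infty$ satisfies
$$\mu(AU^{n+1}\sm AU^n)\leq Cn^{-1+\eps}\mu(AU^n)$$
for all compact sets $A\subset G$ and all $n\geq n_0$. In particular, for
some $c>0$ and $C'<\infty$,
$$cn^{Q-1}\leq\mu(U^{n+1}\sm U^n)\leq C'n^{Q-1+\eps}\quad\forall n\geq n_0.$$
\end{thm}

If $G$ is finitely generated, Gromov's theorem \cite{Gro} provides a
torsion-free nilpotent subgroup $H$ of finite index. Let $s$ be the step
of $H$, and $m$ the torsion-free rank of $H/[H,H]$.

\begin{thm}\label{fg}
Suppose that $G$ is discrete. There is $C<\infty$ such that, for all
finite sets $A\subset G$ and all $n\geq1$,
$$|AU^{n+1}\sm AU^n|\leq\exp\big(C\lambda(n)^{m+s}\big)\frac{|AU^n|}{n}.$$
In particular,
$|U^{n+1}\sm U^n|=O\big(n^{Q-1}\exp(C\lambda(n)^{m+s})\big)$.
\end{thm}

\section{Consequences in ergodic theory}\label{ergo}

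Assume that $G$ is second countable and acts measurably on a standard
probability space $\Omega$, preserving the measure. Let $\pi$ be the
associated representation on $L^p(\Omega)$, $1\leq p<\infty$. For large
$n$, let $\beta_n$ be the normalized Haar measure on $U^n$. The averages
$\pi(\beta_n)f$ converge almost everywhere and in norm \cite{Te}. For
coboundaries we obtain rates which do not depend on the group.

\begin{cor}
Let $f=h-\pi(g)h$, with $h\in L^p(\Omega)$ and $g\in G$. Then
$\|\pi(\beta_n)f\|_p=O(n^{-1+\eps})$ for every $\eps>0$, and
$n^\theta\pi(\beta_n)f\to0$ almost everywhere for every $\theta<1-1/p$.
\end{cor}

\begin{proof}
The operator $\pi(\beta_n)\pi(g)$ is the average of $\pi$ over $U^ng$.
Hence
$$\|\pi(\beta_n)f\|_p\leq\frac{2\mu(U^ng\sm U^n)}{\mu(U^n)}\,\|h\|_p,$$
which is $O(n^{-1+\eps})$ by (\ref{telescope}) and Theorem~\ref{group}.
Taking $\eps<1-1/p-\theta$, we see that
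$\sum_n|n^\theta\pi(\beta_n)f|^p$ is integrable, hence finite almost
everywhere.
\end{proof}

\section{Remarks and questions}

\begin{que}
Can the factor $n^{o(1)}$ be removed? This is what remains of Tessera's
question. Our proof loses a factor on each interval of scales, and the
number of intervals is not bounded. For finitely generated groups of step
at most $2$, the results of \cite{St,Bo} give a positive answer when
$A=\{1\}$.
\end{que}

\begin{que}
The estimate (\ref{tes}) is proved in \cite{Te} also for non-symmetric
generating sets, and for products $U_0\cdots U_n$ of varying sets. Is
every $\delta<1$ admissible there? We do not treat these cases, since the
theorems on asymptotic cones that we quote concern symmetric word metrics.
\end{que}

\begin{rem}
We do not improve the error term in the asymptotics of the volume of
balls. In the other direction, we do not need one. Theorem~\ref{group}
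applies to the examples of \cite{Br} where these asymptotics converge
arbitrarily slowly.
\end{rem}

\section{Proofs}\label{proofs}

We first straighten paths in free nilpotent groups. From this we deduce
Theorem~\ref{carnot}, then Theorem~\ref{main}, and finally the statements
about groups.

\subsection{Two preliminary observations}\label{prelim}

Let $(V,\|\cdot\|)$ be a normed space of dimension $m$. Let $F_s(V)$ be
the free nilpotent Lie group of step $s$ over $V$, a Carnot group with
first layer $V_1=V$. We view it inside the truncated tensor algebra
$\bigoplus_{j=0}^sV^{\otimes j}$. A $1$-Lipschitz path $\gamma$ in
$F_s(V)$ projects to a $1$-Lipschitz path $c$ in $V$, and
$\dot\gamma=\gamma\dot c$ almost everywhere. Conversely, this equation
lifts $1$-Lipschitz paths in $V$ to $1$-Lipschitz paths in $F_s(V)$.

By lifting paths we get the following standard facts. If $\G$ is a
Carnot group of step at most $s$ with first layer $V$, for instance
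$F_{s-1}(V)$, then the natural map $F_s(V)\to\G$ is $1$-Lipschitz, and
every element of $\G$ has a preimage of the same length. If $W\subset V$
is a subspace with the induced norm, the inclusion $F_s(W)\to F_s(V)$ is
$1$-Lipschitz.

In \S\ref{prelim} and \S\ref{straight}, \emph{constants depend only on
$m$ and $s$}. To ensure this, we use John's theorem to fix a Euclidean
norm on $V$ with $\|v\|_2\leq\|v\|\leq\sqrt m\,\|v\|_2$, and we extend it
to the tensor algebra. An orthonormal basis gives a $\sqrt m$-biLipschitz
isomorphism of $F_s(V)$ with the Euclidean model $F_s(\R^m)$. If $g_j$
denotes the component of $g$ in $V^{\otimes j}$, homogeneity and
compactness in that model give
\begin{equation}\label{box}
C^{-1}|g|\leq\max_{1\leq j\leq s}\|g_j\|_2^{1/j}\leq C|g|.
\end{equation}

Our first lemma says that a path which is wide in all directions can
absorb an error in the last layer cheaply. It is essentially contained in
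\cite[\S2.2]{HL}. We include the proof because we need the constant to be
independent of the norm.

\begin{lem}\label{correct}
Let $s\geq2$, and let $\gamma:[t_0,T]\to F_s(V)$ be $1$-Lipschitz, with
projection $c$. Let $w>0$, and assume that
$\max_t|\langle\xi,c(t)-c(t_0)\rangle|\geq w$ whenever $\|\xi\|_2=1$.
Then for all $z\in\exp V_s$,
$$|\gamma(t_0)^{-1}\gamma(T)z|\leq T-t_0+C\big(|z|^s/w\big)^{1/(s-1)}.$$
\end{lem}

\begin{proof}
Choose $t_1\leq\dots\leq t_m$ in $[t_0,T]$ so that the determinant of the
vectors $c(t_j)-c(t_0)$ has maximal absolute value. This value is
positive. By Cramer's rule, every $c(t)-c(t_0)$ is a combination of these
vectors with coefficients in $[-1,1]$. So it is a combination of the
vectors $q_j=c(t_j)-c(t_{j-1})$ with coefficients in $[-m,m]$. It follows
that $\sum_j|\langle\xi,q_j\rangle|\geq w/m$ for every unit vector $\xi$.
Hence the matrix with columns $q_j$ has an inverse of norm at most $C/w$.

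Let $(e_i)$ be an orthonormal basis of $V$. Since $V_s=[V_{s-1},V]$, we
can write $\log z=\sum_i[Z_i,e_i]$ with $Z_i\in V_{s-1}$ and
$\|Z_i\|_2\leq C|z|^s$. Expressing the $e_i$ in the basis $(q_j)$, we get
$$\log z=\sum_{j=1}^m[Y_j,q_j],\qquad Y_j\in V_{s-1},\quad
\|Y_j\|_2\leq C|z|^s/w.$$
Put $y_j=\exp Y_j$ and $h_j=\gamma(t_{j-1})^{-1}\gamma(t_j)$. The bracket
$[Y_j,\log h_j]$ equals $[Y_j,q_j]$ and is central, so
$y_jh_jy_j^{-1}=h_j\exp[Y_j,q_j]$. Therefore
$$\gamma(t_0)^{-1}\gamma(T)z=(y_1h_1y_1^{-1})\cdots(y_mh_my_m^{-1})\,
\gamma(t_m)^{-1}\gamma(T).$$
This element has length at most $T-t_0+2\sum_j|y_j|$, and
$|y_j|\leq C(|z|^s/w)^{1/(s-1)}$ by (\ref{box}).
\end{proof}

The second lemma deals with thin paths. It rests on the usual continuity
of the endpoint with respect to the projected path.

\begin{lem}\label{flatten}
Let $\gamma:[0,b]\to F_s(V)$ be $1$-Lipschitz, with $\gamma(0)=1$. Assume
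that its projection $c$ stays within distance $\eta b$ of a subspace $W$,
where $\eta>0$. Then there is $h\in F_s(W)$, of length at most $b$ in
$F_s(W)$, such that $d(h,\gamma(b))\leq C\eta^{1/(2s)}b$ in $F_s(V)$.
\end{lem}

\begin{proof}
If $\eta\geq1$, take $h=1$. Otherwise, dilate so that $b=1$, and put
$k=\lceil\eta^{-1/2}\rceil$. Choose $p_0=0,p_1,\dots,p_k$ in $W$ with
$\|p_i-c(i/k)\|\leq\eta$. Let $c_1$ be the piecewise affine path with
$c_1(i/k)=p_i$. Its speed is at most $1+2k\eta\leq1+4\sqrt\eta$, and
$\|c_1(t)-c(t)\|\leq\eta+1/k\leq2\sqrt\eta$. So
$\tilde c=c_1/(1+4\sqrt\eta)$ is a $1$-Lipschitz path in $W$, and
$\|\tilde c(t)-c(t)\|\leq6\sqrt\eta$ for all $t$.

Let $\tilde\gamma$ be the lift of $\tilde c$ starting at $1$, and let
$h=\tilde\gamma(1)$. In the tensor algebra,
$$h\gamma(1)^{-1}-1=\int_0^1\tilde\gamma(t)\,(\tilde c-c)'(t)\,
\gamma(t)^{-1}\,dt.$$
The functions $\tilde\gamma$ and $\gamma^{-1}$ and their derivatives are
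bounded by $C$. Integrating by parts, we see that the right side has norm
at most $C\sqrt\eta$. Conjugation by $\gamma(1)$ gives
$\|\gamma(1)^{-1}h-1\|_2\leq C\sqrt\eta$, and (\ref{box}) completes the
proof.
\end{proof}

\subsection{Straightening a path at all scales}\label{straight}

The next proposition is the main step.

\begin{prop}\label{key}
Let $g\in F_s(V)$ satisfy $|g|\leq T$, and let $0<r\leq T$. Then $[r,T]$
is a union of at most $C\lambda(T/r)^{m+s-2}$ intervals $[a,b]$, for each
of which there is $X\in V$ with $\|X\|\leq1$ and
\begin{equation}\label{str}
|\exp(-bX)\,g|\leq T-b+Ca.
\end{equation}
\end{prop}

\begin{proof}
If $m=1$ or $s=1$, then $F_s(V)=V$, and we take the single interval
$[r,T]$ with $X=g/T$. So let $m,s\geq2$, and assume the result for the
pairs $(m,s-1)$ and $(m-1,s)$, for all norms.

Let $\gamma:[0,T]\to F_s(V)$ be a $1$-Lipschitz path from $1$ to $g$,
with projection $c$. Define its width by
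$$w=\min_{\|\xi\|_2=1}\ \max_{0\leq t\leq T}|\langle\xi,c(t)\rangle|,$$
and put $v=\max(w,r)$, so that $r\leq v\leq T$. We shall lower the step
at scales below $v$, and the rank at scales above $v$.

Put $q=2s/(2s-1)$, and cut $[r,T]$ at those of the points
$v\,2^{\pm q^j}$, $j=0,1,2,\dots$, which lie in it. This produces at most
$C\lambda(T/r)$ pieces. As $q\leq s/(s-1)$, each piece $[a,b]$ satisfies
one of the following:
\begin{itemize}
\item[(0)] $b\leq4a$;
\item[(I)] $b\leq v/2$ and $(b/v)^s\leq(a/v)^{s-1}$;
\item[(II)] $a\geq2v$ and $(b/v)^{2s-1}\leq(a/v)^{2s}$.
\end{itemize}
It suffices to divide each piece into at most $C\lambda(T/r)^{m+s-3}$
intervals satisfying (\ref{str}). In case (0), the piece itself satisfies
(\ref{str}) with $X=0$.

\medskip\noindent\emph{Case (I).} Here $v>r$, so $v=w$. Apply the
induction hypothesis to the image of $\gamma(b)$ in $F_{s-1}(V)$, with
$[a,b]$ in place of $[r,T]$. It divides $[a,b]$ into the required number
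of intervals. Let $[a',b']$ be one of them, with its vector $X$. Lifting
to $F_s(V)$, we obtain
$$\exp(-b'X)\gamma(b)=hz,\qquad|h|\leq b-b'+Ca',\qquad z\in\exp V_s.$$
The triangle inequality gives $|z|\leq Cb$.

We correct the error $z$ along the rest of the path. For each unit vector
$\xi$ there is $t$ with $|\langle\xi,c(t)\rangle|\geq w$. Since
$\|c(t)\|_2\leq t$, we have $t\geq w>b$, and
$|\langle\xi,c(t)-c(b)\rangle|\geq w-b\geq w/2$. So Lemma~\ref{correct}
applies to the restriction of $\gamma$ to $[b,T]$. Together with (I), it
gives
$$|\gamma(b)^{-1}gz|\leq T-b+C(b^s/w)^{1/(s-1)}\leq T-b+Ca.$$
As $z$ is central, $\exp(-b'X)g=h\cdot\gamma(b)^{-1}gz$. Since
$a\leq a'$, this element has length at most $T-b'+Ca'$.

\medskip\noindent\emph{Case (II).} Let $\xi$ realize the minimum defining
$w$, and let $W=\xi^\perp$. The path $c$ stays within distance
$\sqrt m\,v$ of $W$. Lemma~\ref{flatten}, with $\eta=\sqrt m\,v/b$, gives
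$h\in F_s(W)$ of length at most $b$ such that
$$d(h,\gamma(b))\leq Cb\,(v/b)^{1/(2s)}\leq Ca,$$
the last inequality being (II). Apply the induction hypothesis to
$h\in F_s(W)$, with $[a,b]$ in place of $[r,T]$. For each of the
resulting intervals $[a',b']$, with its vector $X\in W$, we have
\begin{align*}
|\exp(-b'X)g|&\leq|\exp(-b'X)h|+d(h,\gamma(b))+d(\gamma(b),g)\\
&\leq(b-b'+Ca')+Ca+(T-b).
\end{align*}
This is again at most $T-b'+Ca'$, with a larger constant.
\end{proof}

\subsection{The case of Carnot groups: proof of Theorem~\ref{carnot}}

Constants may now depend on $\G$ and on its norm. Write $V=V_1$ and
$u=d(\cdot,E)$. Let $C_1$ be the constant of Proposition~\ref{key}
increased by $3$. For $r\leq a\leq b$, say that $[a,b]$ is
\emph{straight at} $y\in Y$ if there is $X\in V$ with $\|X\|\leq1$ and
\begin{equation}\label{descent}
u(y\exp(tX))\leq T-t+C_1a\quad\forall t\in[0,b].
\end{equation}
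A subinterval of a straight interval is straight. Every interval $[a,2a]$
with $a\geq r$ is straight: take $X=0$.

\begin{clai}\label{window}
If $[a,b]$ is straight at every point of $Z\subset Y$, then
$\mu(Z_a)\leq C\frac ab\,\mu(Z_b)$.
\end{clai}

\begin{proof}
By continuity and compactness, there are $\theta>0$ and a finite subset
$\mathcal X$ of the unit ball of $V$ with the following property. For
each $X$ in the unit ball, some $X'\in\mathcal X$ satisfies
$d(\exp X,p\exp X')\leq1/2$ whenever $|p|\leq\theta$. After a dilation,
this reads
\begin{equation}\label{cone}
d\big(\exp(tX),\,p\exp(tX')\big)\leq t/2\quad\text{whenever }|p|\leq\theta t.
\end{equation}
For each $y\in Z$, choose $X$ as in (\ref{descent}), and then $X'$. By
dividing $Z$ into $|\mathcal X|$ parts, we may assume that $X'$ is the
same for all $y$.

Put $D=\max(1/\theta,2C_1+4)$. Let $x=yp\in Z_a$, with $y\in Z$ and
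$|p|<a$. For $Da\leq t\leq b$, (\ref{descent}) and (\ref{cone}) give
$$u(x\exp(tX'))\leq T-t/2+C_1a\leq T-2a.$$
But $u>T-r-a\geq T-2a$ on $Z_a$. So $Z_a\exp(tX')$ is disjoint from $Z_a$
for these values of $t$. It follows that the sets
$$Z_a\exp(jDaX'),\qquad j\in\Z,\quad0\leq j\leq b/(Da),$$
are pairwise disjoint. There are at least $b/(Da)$ of them, they all have
measure $\mu(Z_a)$, and they lie in $Z_{2b}$. Hence
$\mu(Z_a)\leq D\frac ab\,\mu(Z_{2b})$.

Finally, take a maximal $2b$-separated subset of $Z$. The open balls of
radius $b$ around its points are disjoint and lie in $Z_b$, while those
of radius $4b$ cover $Z_{2b}$. So $\mu(Z_{2b})\leq4^Q\mu(Z_b)$.
\end{proof}

Put $L=\lfloor\log_2(T/r)\rfloor$ and $r_i=2^ir$ for $0\leq i\leq L$.

\begin{clai}\label{marks}
There is an integer $k\leq C\lambda(T/r)^{m+s-2}$ such that, for each
$y\in Y$, one can mark at most $k$ of the numbers $r_i$, including $r_0$
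and $r_L$, so that the intervals between consecutive marks are straight
at $y$.
\end{clai}

\begin{proof}
Choose $e\in E$ with $d(y,e)\leq T+2r$, and lift $y^{-1}e$ to an element
of $F_s(V)$ of the same length. Apply Proposition~\ref{key} on
$[r,T+2r]$, and project back to $\G$. For each of the intervals $[a,b]$
obtained, there is $X$ with $\|X\|\leq1$ and
$d(y\exp(bX),e)\leq T-b+C_1a$. Since
$d(y\exp(tX),y\exp(bX))\leq b-t$ for $t\leq b$, the interval $[a,b]$ is
straight at $y$.

Mark $r_0$, $r_L$, and both ends of every interval $[r_i,r_{i+1}]$ which
contains an endpoint of one of the $[a,b]$. An interval between
consecutive marks is either some $[r_i,r_{i+1}]$, or has no such endpoint
in its interior, in which case it lies in one of the $[a,b]$. In both
cases it is straight.
\end{proof}

Partition $Y$ according to the set of marks. There are at most $(L+1)^k$
classes. If $Z$ is one of them, we apply Claim~\ref{window} to the
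successive intervals between its marks, and get
$$\mu(Z_r)\leq C^k\frac{r_0}{r_L}\,\mu(Z_{r_L})\leq2C^k\frac rT\,\mu(Y_T).$$
Summing over the classes gives
$\mu(Y_r)\leq2\big(C(L+1)\big)^k\frac rT\,\mu(Y_T)$. Since
$\log(L+1)\leq C\lambda(T/r)$, Theorem~\ref{carnot} follows.\qed

\medskip

We shall use the theorem in the following form. Suppose in addition that
$Y$ is $r$-separated and has diameter at most $3T$. The open balls of
radius $r/2$ around its points are disjoint and lie in $Y_r$, and
$\mu(Y_T)\leq CT^Q$. So the cardinality of $Y$ satisfies
\begin{equation}\label{count}
\#Y\leq(T/r)^{Q-1}\exp\big(C\lambda(T/r)^{m+s-1}\big).
\end{equation}

\subsection{The case of metric measured spaces: proof of Theorem~\ref{main}}

Write $u=d(\cdot,A)$ and $\Sigma=S(A,n)$. No constant below depends on
$A$ or $n$.

\begin{lem}\label{transfer}
Let $x\in\Sigma$, and suppose that
$2(\omega(3R)+c_0+2)\leq\rho\leq R\leq n$. Then $\Sigma\cap B(x,R)$ is
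covered by at most $N(R/\rho)$ balls of radius $\rho$ centered in
$\Sigma$, where
$$N(M)=M^{Q-1}\exp\big(C\lambda(M)^{m+s-1}\big).$$
\end{lem}

\begin{proof}
Let $f:B(x,3R)\to\G$ be given by Property (C), and let
$$E=\{z\in B(x,3R):\ u(z)\leq n-R+c_0+2\}.$$
Take $y\in\Sigma\cap B(x,R)$, and $a\in A$ with $n<d(y,a)\leq n+2$. The
first condition of Definition~\ref{C}, with $t=R$, gives $z$ such that
$d(y,z)\leq R+c_0$ and $d(z,a)\leq n+2-R+c_0$. Since $c_0\leq R$, this
point belongs to $E$. On the other hand, every $z'\in E$ satisfies
$d(y,z')\geq u(y)-u(z')\geq R-c_0-2$. Hence
$$|d(f(y),f(E))-R|\leq c_0+2+\omega(3R)\leq\rho/2.$$

Now let $P$ be a maximal subset of $\Sigma\cap B(x,R)$ whose points are
at mutual distances greater than $\rho$. The map $f$ is injective on $P$,
and $f(P)$ is $\rho/2$-separated, with diameter at most $3R$. We apply
(\ref{count}) to $Y=f(P)$ and the set $f(E)$, with $T=R$ and $r=\rho/2$.
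It gives $\#P\leq N(R/\rho)$ for a suitable constant $C$. The balls of
radius $\rho$ centered in $P$ cover $\Sigma\cap B(x,R)$.
\end{proof}

\noindent{\bf Proof of (\ref{local}).} Given $\eps>0$, fix $M\geq2$ such
that $N(M)\leq M^{Q-1+\eps}$. Since $\omega(R)=o(R)$, there is
$R_1\geq\max(M,R_0)$ such that Lemma~\ref{transfer} applies with
$\rho=R/M$ whenever $R_1\leq R\leq n$. Starting from $B(x,R)$, apply the
lemma repeatedly until the radius falls below $R_1$. If this takes $j$
steps, then $M^j\leq R$. So $\Sigma\cap B(x,R)$ is covered by at most
$M^{j(Q-1+\eps)}\leq R^{Q-1+\eps}$ balls of radius $R_1$. By (\ref{vol}),
each has measure at most $C_0R_1^Q$.

Suppose now that $\omega(R)=O(R^{1-\alpha})$. There is
$R_1\geq\max(3,R_0)$ such that the lemma applies with
$\rho=R^{1-\alpha/2}$ whenever $R_1\leq R\leq n$. Iterating this, the
radius falls below $R_1$ after $j\leq C\lambda(R)$ steps. The product of
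the ratios of successive radii is at most $R$. So the number of balls in
the final covering is at most
$$R^{Q-1}\exp\big(Cj\lambda(R)^{m+s-1}\big)\leq
R^{Q-1}\exp\big(C\lambda(R)^{m+s}\big),$$
and we conclude as before.

\medskip
\noindent{\bf Proof of (\ref{global}).} Let $(a_i)$ be a maximal family
in $A$ with mutual distances greater than $2n$. The balls $B(a_i,n)$ are
disjoint and lie in $B(A,n)$. By (\ref{vol}), there are at most
$C_0n^{-Q}\mu(B(A,n))$ of them. Since $n\geq2$, the balls $B(a_i,4n)$
cover $\Sigma$. Since $n/2\geq R_0$, (\ref{vol}) also shows that a subset
of $B(a_i,4n)$ with mutual distances greater than $n$ has bounded
cardinality. So $\Sigma$ is covered by at most $Cn^{-Q}\mu(B(A,n))$ balls
of radius $n$ centered in $\Sigma$. It remains to apply (\ref{local}), or
its improved form, to each of them with $R=n$.\qed

\subsection{The case of groups: proof of Theorems \ref{group} and \ref{fg}}
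\label{groupproof}

Equip $G$ with the word metric
$d(x,y)=\min\{k\geq0:\ x^{-1}y\in U^k\}$. For nonempty $A$ and integer
$n$ we have $B(A,n)=AU^n$. The first condition of Definition~\ref{C}
holds with $c_0=1$.

\medskip
\noindent{\bf Proof of Theorem~\ref{group}.} We use the following results
of Breuillard \cite[Theorem 1.1 and Corollary 1.9]{Br}, which extend
those of Pansu \cite{Pan}. The pointed spaces $(G,\frac1nd,1)$ converge,
in the Gromov--Hausdorff sense, to a Carnot group $\G$ with a sub-Finsler
distance. Moreover $\mu(U^n)/n^Q$ has a finite positive limit, where $Q$
is the homogeneous dimension of $\G$.

The first statement provides, after a dilation, maps $B(1,R)\to\G$ which
change distances by $o(R)$. By left invariance the same maps serve for
all centers, so $G$ has Property (C). The second statement gives
(\ref{vol}). The upper bounds now follow from Theorem~\ref{main}, and the
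lower bound from Proposition~\ref{lower}.\qed

\medskip
\noindent{\bf Proof of Theorem~\ref{fg}.} Bounded values of $n$ are
absorbed by the constant, since $|AU^{n+1}|\leq|U|\,|AU^n|$. By
Theorem~\ref{main}, it is therefore enough to show that $G$ has Property
(C) with polynomial rate, with model the asymptotic cone of $H$. This
cone is a Carnot group of rank $m$, step $s$ and homogeneous dimension
$Q$.

For $H$ itself this is the main theorem of \cite{BL}. It states that, for
any finite symmetric generating set $U'$ of $H$ containing $1$, the word
ball of radius $n$, rescaled by $1/n$, is at Gromov--Hausdorff distance
$O(n^{-\alpha})$ from the unit ball of the cone, for some $\alpha>0$.

To pass to $G$ we use two results of Bodart \cite[\S\S2.1--2.2]{Bo}. He
associates to $U$ a finite generating family of $H$ with positive integer
weights $\sigma$. Both are symmetric when $U$ is. Write $|h|_\sigma$ for
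the weighted word length. He proves that there is $\kappa<1$ such that,
for all $h\in H\sm\{1\}$:
\begin{itemize}
\item $|h|_\sigma\leq|h|_U\leq|h|_\sigma+O(|h|_\sigma^\kappa)$;
\item $h$ is a product $x_1^{k_1}\cdots x_j^{k_j}$ of positive powers of
generators, with $j=O(|h|_\sigma^\kappa)$ and
$\sum_ik_i\sigma(x_i)\leq|h|_\sigma+O(|h|_\sigma^\kappa)$.
\end{itemize}
Let $D$ be a common multiple of the weights, and let
$U'=\{h\in H:\ |h|_\sigma\leq D\}$. Clearly $|h|_\sigma\leq D|h|_{U'}$.
For a generator $x$, the power $x^k$ is a product of
$\lceil k\sigma(x)/D\rceil$ elements of $U'$. So the second statement
gives $D|h|_{U'}\leq|h|_\sigma+O(|h|_\sigma^\kappa)$. Combining this with
the first, we get
$$|h|_U=D|h|_{U'}+O(|h|_U^\kappa).$$
Finally, every point of $G$ lies within a bounded distance of $H$. Send
it to a nearest point of $H$, apply the map given by \cite{BL} for $U'$,
and dilate by $D$. On $B(1,R)$, the resulting map changes distances by
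$O(R^{\kappa}+R^{1-\alpha}+1)$. So the rate is polynomial.\qed

\end{document}
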